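\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\title[Wronskians and GIT stability]{On Wronskians and GIT stability of stable pairs and log Fano pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\dm}{\mathfrak{m}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
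\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
We enrich the Hilbert point of a canonically polarized pair by the Wronskians of its sections, and show that the resulting point of a Grassmannian is GIT stable if and only if the pair is semi-log-canonical. Consequently, in every dimension, the KSBA moduli spaces are GIT quotients of projective schemes for ample linearizations, up to seminormalization. For a log Fano pair, the same point is stable (resp.\ unstable) if the pair is K-stable (resp.\ K-unstable).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A long-standing question on K-stability is whether it is a stability in the sense of geometric invariant theory (GIT). A canonically polarized variety is K-stable exactly when it is semi-log-canonical (slc), by Odaka \cite{O1,O2}. These varieties, and more generally the \emph{stable pairs} (slc pairs with $K_X+\Delta$ ample), form the moduli spaces of Koll\'ar, Shepherd-Barron and Alexeev (KSBA) \cite{K23}. For curves, Mumford and Gieseker obtained this space as the GIT quotient of Chow or Hilbert points \cite{M,G}.

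Their method fails in higher dimensions. A variety of dimension $n$ with a point of multiplicity larger than $(n+1)!$ is asymptotically unstable \cite{M}, and Wang and Xu \cite{WX} showed that asymptotically Chow semistable limits need not exist. Viehweg's construction \cite{V} works on an open part of the Hilbert scheme, and the CM line bundle is not ample on the whole of it \cite{FR}. The projectivity of the KSBA spaces was instead deduced from semipositivity theorems \cite{Fn,KP}. One can manufacture a quotient presentation afterwards from an ample line bundle on the moduli space. What has been missing is a point of a projective space, defined directly from the pair, whose Hilbert--Mumford stability singles out the slc pairs.

The purpose of this paper is to give such a point. Fujita \cite{F} showed that K-stability of a $\Q$-Fano variety is controlled by the behavior of Berman's determinant $\det(s_i(x_j))$ \cite{B} near the diagonal. We let the points $x_j$ collide, so that the determinant becomes a Wronskian, and we treat Wronskians as algebraic operations on the same footing as products.

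\begin{definition}\label{W_dfn}
A \emph{pair} $(X,\Delta)$ consists of a connected projective demi-normal scheme $X$ of pure dimension $n\geq 1$ and an effective $\Q$-divisor $\Delta$ with no component in the singular locus, such that $K_X+\Delta$ is $\Q$-Cartier. Assume that $\epsilon(K_X+\Delta)$ is ample, where $\epsilon=\pm1$. Fix $k\in\Z_{>0}$ such that $H:=\epsilon k(K_X+\Delta)$ is Cartier and $R:=\bigoplus_{m\geq0}H^0(X,mH)$ is generated by $V:=R_1$. Set $N_m:=\dim R_m$, $N:=N_1$ and $d:=(H^n)$.

For $r\in\Z_{>0}$, set $p:=\binom{n+r}{n}$ and $q:=\binom{n+r}{n+1}=pr/(n+1)$. We call $(m,r)$ \emph{admissible} if $r<m$ and $k\mid q$. In this case set $m*r:=pm+\epsilon q/k$, which is larger than $m$. Let $s_1,\dots,s_p\in R_m$. Near a smooth point write $s_i=f_i\mathbf e$, where $\mathbf e$ generates $\sO_X(mH)$, and take a frame of vector fields $\partial_1,\dots,\partial_n$ with dual volume form $\Omega_\partial$. Set
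\[
W_r(s_1,\dots,s_p):=\det\bigl(\partial^\beta f_i\bigr)_{|\beta|\leq r,\ 1\leq i\leq p}\cdot\mathbf e^{p}\,\Omega_\partial^{\,q}.
\]
By the inclusion $\omega_X^q\subset\omega_X^q(q\Delta)$ on the smooth locus, this defines the \emph{Wronskian} $W_r\colon\bigwedge^pR_m\to R_{m*r}$ (see Lemma \ref{W_lem}).
\end{definition}

\begin{definition}\label{pt_dfn}
Define finite-dimensional representations of $\GL(V)$ by $\Phi_1:=V$ and, for $l\geq2$,
\[
\Phi_l:=\bigoplus_{0<i<l}\Phi_i\otimes\Phi_{l-i}\ \oplus\bigoplus_{\substack{(m,r)\text{ admissible}\\ m*r=l}}\textstyle\bigwedge^{p}\Phi_m.
\]
They depend only on $V$, $n$, $k$ and $\epsilon$. Products and Wronskians give a surjection $\Phi_l\to R_l$. The corresponding point $[X,\Delta]_l$ of the Grassmannian $\Gr_l$ of $N_l$-dimensional quotients of $\Phi_l$ is the \emph{$l$-th Wronskian point}. For $\theta\in\Q$, a point of $\Gr_l$ is \emph{$\theta$-stable} (resp.\ \emph{$\theta$-semistable}, \emph{$\theta$-unstable}) if it is so for $\GL(V)$ and the ample $\Q$-linearization
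\[
\sO_{\Gr_l}(1)\otimes(\det V)^{-\theta lN_l/N}.
\]
\end{definition}

For $\theta=1$ one recovers the semistability of the Hilbert point (Remark \ref{Hilb_rmk}). Moving $\theta$ towards $0$ repairs the failure described above.

\begin{thm}[Main Theorem]\label{mainthm}
Let $(X,\Delta)$ be a pair with $K_X+\Delta$ ample.
\begin{enumerate}
\item If $(X,\Delta)$ is slc and $0<\theta<1/(2^{n+1}d)$, then $[X,\Delta]_l$ is $\theta$-stable for all sufficiently divisible $l$.
\item If $(X,\Delta)$ is not slc and $\theta>0$ is sufficiently small, then $[X,\Delta]_l$ is $\theta$-unstable for all large $l$.
\end{enumerate}
\end{thm}

For a log Fano pair (a klt pair with $\epsilon=-1$) one moves $\theta$ in the other direction. Let $\delta_k$ be the invariant of Fujita and Odaka \cite{FO}, that is, the infimum of $\lct(X,\Delta;\frac1{kN}\sum_i\dv(s_i))$ over all bases $s_1,\dots,s_N$ of $V$. It converges to a number $\delta$ as $k\to\infty$. The pair is K-stable (resp.\ K-unstable) if and only if $\delta>1$ (resp.\ $\delta<1$) \cite{FO,BJ,LXZ}.

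\begin{thm}\label{fanothm}
Let $(X,\Delta)$ be a log Fano pair and let $\theta$ be sufficiently large, depending on the pair and on $k$.
\begin{enumerate}
\item If $\delta_k>1$, then $[X,\Delta]_l$ is $\theta$-stable for all sufficiently divisible $l$.
\item If $\delta_k<1$, then $[X,\Delta]_l$ is $\theta$-unstable for all $l$.
\end{enumerate}
Thus, for sufficiently divisible $k$, K-stable pairs are GIT stable and K-unstable pairs are GIT unstable.
\end{thm}

Stability holds uniformly in bounded families, which gives the following.

\begin{thm}\label{modthm}
Let $M$ be a connected component of the KSBA moduli space of stable pairs with given dimension, volume and common denominator of the coefficients. There are $k$, $\theta$ and $l$ with the following properties. Let $P\subset\Gr_l$ be the reduced closure of the $\GL(V)$-orbits of the Wronskian points of the pairs in $M$.
\begin{enumerate}
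\item The $\theta$-semistable locus of $P$ is exactly the union of these orbits, and all its points are $\theta$-stable.
\item The closed points of $P\git_\theta\GL(V)$ correspond bijectively to those of $M$, and this identifies the seminormalizations of the two spaces.
\end{enumerate}
The same holds for any connected component of a K-moduli space of log Fano pairs all of whose points are K-stable.
\end{thm}

Two things are left open. Our value of $l$ is not effective, and Theorem \ref{fanothm} does not decide the stability of strictly K-semistable log Fano pairs.

The paper is arranged as follows. Section \ref{prelim_section} translates stability into a statement on filtrations, and collects what we need on Okounkov bodies and blow-ups. Section \ref{P1_section} illustrates the definitions on $\pr^1$. Section \ref{key_section} is the core of the paper. We show there that Wronskians make the concave transform of a filtration monotone in a direction given by log discrepancies. On a log canonical (lc) pair, we deduce that the smallest slope of the filtration is monotone too. The induction on the dimension refines linear series along divisors, as in the method of Abban and Zhuang \cite{AZ}. Section \ref{proof_section} contains the proofs of the three theorems.

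The ground field $\Bbbk$ is algebraically closed of characteristic zero. For singularities of pairs we follow \cite{K13}. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over the normalization of a pair, the conductor being counted in the boundary.

\section{Preliminaries}\label{prelim_section}

\subsection{Wronskians and the numerical criterion}

The order of a section along a divisor is computed with a local generator of the line bundle. It is $\infty$ if the section vanishes on the relevant component of $X$.

\begin{lemma}\label{W_lem}
The map $W_r\colon\bigwedge^pR_m\to R_{m*r}$ is well defined. For every prime divisor $E$ over $X$ we have
\[
\ord_EW_r(s_1,\dots,s_p)\geq\sum_i\ord_E(s_i)-qA(E).
\]
\end{lemma}

\begin{proof}
A change of frame by a matrix $g$ multiplies $(\partial^\beta f_i)$ by a block triangular matrix with diagonal blocks $\operatorname{Sym}^jg$, $0\leq j\leq r$. Its determinant is $(\det g)^q$. Multiplying all $f_i$ by a function $h$ multiplies the determinant by $h^p$. So $W_r$ is well defined on the smooth locus. On the normalization, it is a regular section of $\sO(pmH)\otimes\omega^q$ at the generic points of the conductor. As a section of $(m*r)H$ it therefore vanishes along the conductor. Hence it is regular at the nodes, and everywhere by the $S_2$ property.

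Take coordinates at a general point of $E$ with $E=(z_1=0)$, and use the frame $z_1\partial/\partial z_1,\partial/\partial z_2,\dots,\partial/\partial z_n$. These derivations do not decrease $\ord_E$. A local generator of $k(K_X+\Delta)$ is $h\Omega_\partial^k$ with $\ord_Eh=kA(E)$. The inequality follows.
\end{proof}

A \emph{filtration} $\sF$ is given by a real-valued function $\wt$ on the nonzero homogeneous elements, with $\wt(0)=\infty$, such that each $\sF^tR_m:=\{s\in R_m\mid\wt(s)\geq t\}$ is a subspace and $\wt(ss')\geq\wt(s)+\wt(s')$. It is a \emph{Wronskian filtration} if moreover
\[
\wt\bigl(W_r(s_1,\dots,s_p)\bigr)\geq\sum_i\wt(s_i)
\]
for all admissible $(m,r)$ and $s_i\in R_m$. Let $\mu_l(\sF)$ be the sum of the $N_l$ jumping numbers of $\sF$ on $R_l$, divided by $lN_l$.

A basis of $V$ with weights $w=(w_1\geq\dots\geq w_N)$ gives a filtration on each $\Phi_l$, and hence a quotient filtration $\sF_w$ on $R$. This is the smallest Wronskian filtration with the given weights on $V$. Set $\bar w:=\frac1N\sum w_i$. The largest weight of a Pl\"ucker coordinate not vanishing at $[X,\Delta]_l$ is $lN_l\mu_l(\sF_w)$. Thus the Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK} reads as follows.

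\begin{lemma}\label{HM_lem}
The point $[X,\Delta]_l$ is $\theta$-stable (resp.\ $\theta$-semistable) if and only if $\mu_l(\sF_w)>\theta\bar w$ (resp.\ $\geq\theta\bar w$) for all bases of $V$ and all nonzero rational weights $w$.
\end{lemma}

\begin{remark}\label{Hilb_rmk}
The filtration $\sF_w$ contains the one generated by products alone. The two agree on $R_l$ once we add $\epsilon C$, $C\gg0$, to all the weights. Hence $[X,\Delta]_l$ is $1$-semistable if and only if the $l$-th Hilbert point of $X$ is semistable.
\end{remark}

\subsection{Okounkov bodies}

Let $Y$ be a normal projective variety of dimension $n$. A \emph{flag} on $Y$ is a valuation $\nu$ of $\Bbbk(Y)/\Bbbk$ with value group $\Z^n$, ordered lexicographically. It is evaluated on sections by means of a local generator at its center.

Choose $z_1,\dots,z_n\in\Bbbk(Y)$ whose values are the standard basis of $\Z^n$. Set $\partial_i:=z_i\partial/\partial z_i$ and $\Omega_z:=\bigwedge_i dz_i/z_i$. The embedding of $\Bbbk(Y)$ in the field of iterated Laurent series in the $z_i$ shows that
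\begin{equation}\label{der_eq}
\nu(\partial_if-a_if)>a\qquad\text{if }\nu(f)=a=(a_1,\dots,a_n).
\end{equation}
If $b(K_Y+B)$ is Cartier with local generator $\Omega$ at the center of $\nu$, we set
\[
A_B(\nu):=\tfrac1b\,\nu\bigl(\Omega/\Omega_z^{\,b}\bigr)\in\Q^n.
\]
By \eqref{der_eq}, this does not depend on the choice of the $z_i$.

Let $D$ be an ample Cartier divisor and let $S\subset\bigoplus_jH^0(Y,jD)$ be a graded subalgebra. We call $S$ \emph{birational} if some $S_j$ defines a birational map onto its image. Set $\vol(S):=\limsup n!\dim S_j/j^n$. The \emph{Okounkov body} $O_\nu(S)$ is the closure of $\{\nu(s)/j\mid 0\ne s\in S_j\}$. For the whole section ring we write $O_\nu(D)$.

\begin{thm}[{\cite{KK,LM}}]\label{KK_thm}
\begin{enumerate}
\item If $S$ is birational, then $\vol(S)=n!\vol(O_\nu(S))>0$. Moreover, $\lim_jn!\dim(S_m)^j/(jm)^n$ is arbitrarily close to $\vol(S)$ for sufficiently divisible $m$.
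\item Let $\Gamma$ be a subsemigroup of a lattice, and let $C$ be a closed cone such that $C\setminus\{0\}$ lies in the interior of the cone spanned by $\Gamma$. Then $\Gamma$ contains all points of $C$ which are far from $0$ and lie in the group generated by $\Gamma$.
\end{enumerate}
\end{thm}

We call $S$ \emph{full} if it is birational and $\vol(S)=(D^n)$. For birational $S$ this means $O_\nu(S)=O_\nu(D)$ for one, or every, flag. If $S$ is full, each rational interior point of $O_\nu(D)$ has the form $\nu(s)/j$ with $s\in S_j$.

For smooth $Y$ the next lemma is due to Boucksom \cite[Appendix]{Sz}.

\begin{lemma}\label{base_lem}
If $S$ is birational but not full, then there is a closed point $y\in Y$ with the following property. For each prime divisor $E$ over $Y$ with center $y$, there is $\gamma>0$ such that $\ord_E(s)\geq\gamma j$ for all $j$ and all $s\in S_j$.
\end{lemma}

\begin{proof}
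Let $j$ run through large factorials. On a resolution of the base ideal of $S_j$, write $D=P_j+F_j$, where $jF_j$ is the fixed part. Then $P_j$ is nef, $(P_j^n)\leq\vol(S)$, and the $F_j$ decrease after pullback to common models.

Suppose that the coefficient of $F_j$ at each prime divisor over $Y$ tends to $0$. We show by induction on $i$ that $(P_j^i\cdot Q)\to(D^i\cdot Q)$ for each product $Q$ of $n-i$ Cartier divisors on a birational model. To pass from $i$ to $i+1$, we may take $Q$ to be a product of $n-i-1$ nef divisors on a model $Y_1$. For $j'\leq j$ we have
\[
0\leq(F_j\cdot P_j^i\cdot Q)\leq(F_{j'}\cdot P_j^i\cdot Q)\xrightarrow{\ j\to\infty\ }(F_{j'}\cdot D^i\cdot Q).
\]
The last number depends only on the pushforward of $F_{j'}$ to $Y_1$, so it tends to $0$ as $j'\to\infty$. This completes the induction. The case $i=n$ gives $\vol(S)\geq(D^n)$, a contradiction.

Hence there are a prime divisor $F$ on a smooth model and $\gamma'>0$ with $\ord_F\geq\gamma'j$ on every $S_j$. Take a closed point $y'\in F$ and let $y\in Y$ be its image. By Izumi's theorem \cite{R}, there is a constant $C$ with $\ord_F\leq\ord_{y'}\leq C\ord_E$ on $\sO_{Y,y}$.
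\end{proof}

\subsection{A blow-up}

\begin{lemma}\label{blow_lem}
Let $(Y,B)$ be a projective lc pair of dimension $n\geq1$, let $H$ be very ample, and let $y\in Y$ be a closed point. There is a projective birational morphism $\pi\colon Y'\to Y$ from a normal variety, which is an isomorphism away from $y$, with the following properties.
\begin{enumerate}
\item $E:=\pi^{-1}(y)_{\mathrm{red}}$ is a $\Q$-Cartier prime divisor.
\item $\pi^*(K_Y+B)+A(E)E=K_{Y'}+E+B'$ with $B'\geq0$ and $(Y',E+B')$ lc.
\item If $e:=\ord_E(\dm_y)$, then $0\leq A(E)\leq ne$, and $\pi^*H-aE$ is ample for $0<a<e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=1$ take $Y'=Y$. Let $n\geq2$. Let $E$ be a divisor with center $y$ computing $c:=\lct(Y,B;\dm_y)\geq0$. Let $\Gamma$ be $c$ times the average of many general members of $|H|$ through $y$. Then $(Y,B+\Gamma)$ is lc with lc place $E$, and $c\leq n$ by \cite[18.22]{K+}. Thus $A(E)=ce\leq ne$.

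Take a crepant $\Q$-factorial dlt model $(Y'',\Theta)$ of $(Y,B+\Gamma)$ on which $E$ appears \cite[1.38]{K13}. Since $K_{Y''}+\Theta$ is $\Q$-linearly trivial over $Y$, the pair $(Y'',\Theta-E)$ has a good minimal model over $Y$ by \cite[Theorem 1.1]{Bir}. So the algebra of the ideals $\mathfrak a_j:=\{\ord_E\geq j\}$ is finitely generated. Let $Y'$ be its Proj. For divisible $j$, the only Rees valuation of $\mathfrak a_j$ is $\ord_E$. This gives (1) and the $\pi$-ampleness of $-E$. We get (2) from the crepant pullback of $(Y,B+\Gamma)$ by discarding the strict transform of $\Gamma$.

It remains to see that $\pi^*H-eE$ is nef. It is positive on curves in $E$. For any other curve, choose $H_y\in|H|$ through $y$ not containing the image of the curve. Then $\pi^*H_y-eE$ is effective and does not contain the curve.
\end{proof}

\section{The projective line case}\label{P1_section}

Let $X=\pr^1$ with affine coordinate $u$, and let $\Delta=\sum a_i[u_i]$ with all $u_i\neq\infty$ and $\sum a_i\neq2$. The Hilbert point is that of a rational normal curve, so it does not see $\Delta$. The Wronskian point does. Identify $R_m$ with the polynomials of degree at most $md$. Then $q=r(r+1)/2$ and
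\[
W_r(f_0,\dots,f_r)=\prod_i(u-u_i)^{qa_i}\cdot\det\bigl(f_\alpha^{(\beta)}\bigr)_{0\leq\alpha,\beta\leq r}.
\]
For $f_\alpha=(u-u_1)^{b+\alpha}$, the order of the Wronskian at $u_1$ is $\sum_\alpha(b+\alpha)-q(1-a_1)$. Thus Wronskians push a linear series into a base point at $u_1$ exactly when $a_1>1$, that is, when the pair is not lc at $u_1$.

Now let $\Delta=0$ and $\theta>1$. We claim that $[\pr^1,0]_l$ is $\theta$-semistable for sufficiently divisible $l$. It is not stable, since $\operatorname{PGL}_2$ fixes it. As this group acts irreducibly on $V$, Kempf's theorem \cite{Ke} reduces the claim to constant weights. For $w=(-1,\dots,-1)$ we have $\mu_l\geq-1>-\theta$. For $w=(1,\dots,1)$, each $R_m$ is irreducible and so has a single jumping number $m\mu_m$. Products give $\mu_{jm}\geq\mu_m$. If $2k\mid r$ and $m=2r$, the Wronskian gives $\mu_{m*r}\geq\mu_m/(1-\frac1{4k})$. Hence $\mu_l>\theta$ for sufficiently divisible $l$.

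\section{Key propositions}\label{key_section}

\begin{definition}\label{sys_dfn}
Let $Y$ be a normal projective variety of dimension $n\geq0$ with an ample Cartier divisor $H$. A \emph{filtered system} on $Y$ consists of:
\begin{itemize}
\item a lattice $\Lambda$, a linear map $\deg\colon\Lambda\to\Z$, and an open convex cone $U\subset\Lambda_\R$ on which $\deg>0$;
\item subspaces $T_u\subset H^0(Y,\deg(u)H)$ for $u\in U\cap\Lambda$, such that $T_uT_{u'}\subset T_{u+u'}$ and each algebra $T(u):=\Bbbk\oplus\bigoplus_{j>0}T_{ju}$ is full;
\item a filtration $\wt$ on $\bigoplus T_u$ with $|\wt(s)|\leq C\|u\|$ for $0\neq s\in T_u$, where $C$ is a constant.
\end{itemize}
For a flag $\nu$, let $C_\nu$ be the open convex cone of all $(u,a)\in U\times\R^n$ with $a$ in the interior of $\deg(u)O_\nu(H)$. For rational $x\in C_\nu$, set
\[
G_\nu(x):=\sup\bigl\{\wt(s)/j\bigm|j\in\Z_{>0},\ 0\neq s\in T_u,\ (u,\nu(s))=jx\bigr\}.
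\]
This function is homogeneous, superadditive and locally bounded. So it extends to a continuous concave function on $C_\nu$, the concave transform of \cite{BC}. For rational $u\in U$, the \emph{smallest slope} is
\[
\lambda(u):=\inf\{G_\nu(u,a)\mid(u,a)\in C_\nu\}.
\]
\end{definition}

For $u\in U\cap\Lambda$, let $T^t(u)\subset T(u)$ be the subalgebra with graded pieces $\{s\in T_{ju}\mid\wt(s)\geq jt\}$. It is birational as soon as some nonzero $s\in T_{ju}$ has $\wt(s)>jt$, as one sees by multiplying by high powers of $s$. If $T^t(u)$ is full, then $G_\nu(u,\cdot)\geq t$. If $G_\nu(u,\cdot)>t$, then $T^t(u)$ is full. Hence
\begin{equation}\label{lambda_eq}
\lambda(u)=\sup\{t\mid T^t(u)\text{ is full}\}.
\end{equation}
In particular $\lambda$ does not depend on $\nu$.

\begin{proposition}\label{mono_prop}
Let $(Y,B)$ be a projective lc pair with a filtered system, and let $\kappa\in\Lambda_\Q$, $c\in\R$. For a flag $\nu$ set $\xi_\nu:=(\kappa,-A_B(\nu))$. Assume that, for every flag $\nu$,
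\[
G_\nu(x+\tau\xi_\nu)\geq G_\nu(x)+c\tau\qquad(\tau>0;\ x,\,x+\tau\xi_\nu\in C_\nu).
\]
Then $\lambda(u+\tau\kappa)\geq\lambda(u)+c\tau$ whenever $u$ and $\tau>0$ are rational and $u,u+\tau\kappa\in U$.
\end{proposition}

\begin{proof}
We use induction on $n$. If $n=0$, then $\lambda=G_\nu$. Let $n\geq1$. Passing to a sublattice of finite index changes neither $G_\nu$ nor $\lambda$, so we may assume that $H$ is very ample. Subdividing the segment, we may assume $n\tau<\deg(u)$. By homogeneity we may assume $u_1:=u+\tau\kappa\in\Lambda$.

Fix $t>\lambda(u_1)$. If $T^t(u_1)$ is birational, let $y$ be the point given by \eqref{lambda_eq} and Lemma \ref{base_lem}. Otherwise $\wt\leq jt$ on every $T_{ju_1}\setminus\{0\}$, and we let $y$ be any closed point. Take $\pi$, $E$ and $e$ as in Lemma \ref{blow_lem}. In both cases there is $\gamma>0$ such that
\begin{equation}\label{small_eq}
s\in T_{ju_1},\ \ord_E(s)<\gamma j\quad\Longrightarrow\quad\wt(s)\leq jt.
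\end{equation}

Let $\bar E$ be the normalization of $E$ and let $B_E$ be the different of $(Y',E+B')$ on it. The pair $(\bar E,B_E)$ is lc by adjunction \cite[\S4.1]{K13}. Choose $\rho\in\Z_{>0}$ such that $\rho E$ is Cartier and $H':=-\rho E|_{\bar E}$ is very ample. Trivialize $H$ near $y$. Set $\Lambda':=\Lambda\times\rho\Z$, $\deg'(v,a):=a/\rho$ and
\[
U':=\{(v,a)\mid v\in U,\ 0<a<e\deg(v)\}.
\]
Let $T'_{(v,a)}$ be the image of $\{s\in T_v\mid\ord_E(s)\geq a\}$ in $H^0(\bar E,(a/\rho)H')$. The weight of an element of $T'_{(v,a)}$ is the largest weight of a lift.

\begin{claim}\label{ref_claim}
This is a filtered system on $\bar E$. It satisfies the assumption of the proposition for $B_E$, $\kappa':=(\kappa,-A(E))$ and $c$. Its smallest slope satisfies $\lambda'(v,a)\geq\lambda(v)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{ref_claim}]
Let $\nu'$ be a flag on $\bar E$. A uniformizer $z_1$ of $\ord_E$ gives the flag
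\[
\nu(f):=\bigl(\ord_Ef,\ \nu'((f/z_1^{\ord_Ef})|_E)\bigr)
\]
on $Y$. Let $g$ be a local equation of $\rho E$ at the center of $\nu$ on $Y'$. There is a linear automorphism $\Psi$ of $\Q^n$ such that
\[
\Psi(\nu(f))=\bigl(a,\ \nu'((f/g^{a/\rho})|_E)\bigr)\qquad\text{if }a=\ord_Ef\in\rho\Z.
\]
So $\Psi$ sends the value of a section to its order along $E$ together with the value of its image in $T'$.

Let $\Omega=h\Omega_z^b$ generate $b(K_Y+B)$ at $y$, with $b$ sufficiently divisible. Then $\ord_Eh=bA(E)$, and $g^{-bA(E)/\rho}\Omega$ generates $b(K_{Y'}+E+B')$. By the definition of the different, its residue generates $b(K_{\bar E}+B_E)$. Therefore
\begin{equation}\label{adj_eq}
\Psi(A_B(\nu))=\bigl(A(E),A_{B_E}(\nu')\bigr).
\end{equation}

Fix $(v,a)\in U'\cap\Lambda'$ and set $D:=\deg(v)H$. The divisor $\pi^*D-a'E$ is ample for all $a'$ near $a$. So $a$ is interior to the first projection of $O_\nu(D)$. By Serre vanishing, the sections of multiples of $\pi^*D-aE$ restrict to a full algebra on $\bar E$. Hence $\Psi(O_\nu(D))$ contains $\{a\}\times O_{\nu'}((a/\rho)H')$. By convexity, interior points of $O_{\nu'}((a/\rho)H')$ correspond to interior points of $O_\nu(D)$. Since $T(v)$ is full, the rational ones are attained by $T'(v,a)$. Thus the Okounkov body of $T'(v,a)$ is all of $O_{\nu'}((a/\rho)H')$.

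Next, every nonzero rational function on $E$ is the restriction of some $s/s'$ with $s,s'\in T_{jv}$ of the same order $a_0$ along $E$. Apply Theorem \ref{KK_thm} (2) to the semigroup of degrees and orders of $T(v)$. For sufficiently divisible $J$ it gives $s''\in T_{(J-j)v}$ of order $Ja-a_0$. The function is the ratio of the images of $ss''$ and $s's''$. So $T'(v,a)$ is birational, and hence full.

We have seen that $\mathrm{id}\times\Psi^{-1}$ maps $C_{\nu'}$ into $C_\nu$. By the definition of the weights on $T'$, the function $G_{\nu'}$ is the pullback of $G_\nu$. The remaining assertions follow from this and \eqref{adj_eq}.
\end{proof}

We have $0\leq\tau A(E)\leq\tau ne<e\deg(u)$. So $(u,a+\tau A(E))$ and $(u_1,a)$ lie in $U'$ for small rational $a>0$, and their difference is $\tau\kappa'$. Take also $a<\gamma$. By \eqref{small_eq}, the induction hypothesis and Claim \ref{ref_claim},
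\[
t\geq\lambda'(u_1,a)\geq\lambda'(u,a+\tau A(E))+c\tau\geq\lambda(u)+c\tau.
\]
Letting $t\to\lambda(u_1)$ completes the proof.
\end{proof}

We return to the setting of Definition \ref{W_dfn}. Let $\sF$ be a Wronskian filtration with $|\wt|\leq Cm$ on $R_m\setminus\{0\}$. Let $Y$ be the normalization of an irreducible component of $X$, and let $K_Y+B$ be the pullback of $K_X+\Delta$. The images $T_m$ of $R_m$ in $H^0(Y,mH)$ form the homogeneous coordinate ring of that component, which is full. With the quotient weights they form a filtered system with $\Lambda=\Z$ and $U=\R_{>0}$, and the Wronskian inequality still holds in it.

\begin{proposition}\label{der_prop}
For every flag $\nu$ on $Y$, the derivative of $G_\nu$ in the direction $\xi:=(\epsilon/k,-A_B(\nu))$ is nonnegative wherever $G_\nu$ is differentiable.
\end{proposition}

\begin{proof}
By homogeneity it suffices to consider a point of differentiability $x=(1,a)$. Fix small $\eta,\eta'>0$. For $m\to\infty$ choose $b\in\Z^n$ and a multiple $r$ of $k(n+1)!$ with $b/m\to a$ and $r/m\to\eta$. Then $(m,r)$ is admissible.

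The semigroup
\[
\{(m,\nu(s),t)\in\Z^{n+2}\mid0\neq s\in T_m,\ t\leq\wt(s)\}
\]
generates $\Z^{n+2}$. The interior of its cone contains the region strictly below the graph of $G_\nu$. By Theorem \ref{KK_thm} (2), for large $m$ and every $\alpha\in\Z_{\geq0}^n$ with $|\alpha|\leq r$, there is $s_\alpha\in T_m$ with
\[
\nu(s_\alpha)=b+\alpha,\qquad\wt(s_\alpha)\geq G_\nu(m,b+\alpha)-\eta'm.
\]

We compute the Wronskian $W$ of these $p$ sections in the frame $z_i\partial/\partial z_i$. The matrix $((b+\alpha)^\beta)_{|\alpha|,|\beta|\leq r}$ is invertible, because a polynomial of degree at most $r$ vanishing at all the points $b+\alpha$ is zero. By \eqref{der_eq}, $W\neq0$ and
\[
(m*r,\nu(W))=\sum_\alpha(m,b+\alpha)+q\xi.
\]
On the other hand $\wt(W)\geq\sum_\alpha\wt(s_\alpha)$. Divide by $pm$, let $m\to\infty$, and then let $\eta'\to0$. With $\mathbf 1:=(0,1,\dots,1)$ we obtain
\[
G_\nu\Bigl(x+\frac{\eta}{n+1}(\mathbf 1+\xi)\Bigr)\geq\int_\Sigma G_\nu(1,a+\eta y)\,dy,
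\]
where $dy$ is the uniform probability measure on the standard simplex $\Sigma\subset\R^n$. The right-hand side is $G_\nu(x)+\frac\eta{n+1}dG_\nu|_x(\mathbf1)+o(\eta)$. Comparing first order terms in $\eta$ gives $dG_\nu|_x(\xi)\geq0$.
\end{proof}

Let $\sG$ be the Wronskian filtration $\sF_w$ for $w=(-1,\dots,-1)$. Its weights on $R_m\setminus\{0\}$ lie in $[-m,0]$.

\begin{proposition}\label{key_prop}
\begin{enumerate}
\item Let $(X,\Delta)$ be slc with $\epsilon=1$, and let $\eta>0$. Then there is $m$ such that
\[
\dim(\sG^{-\eta m}R_m)^j\geq(1-\eta)N_{jm}\qquad\text{for all }j\gg0.
\]
\item Let $(X,\Delta)$ be log Fano and let $\sF$ be a Wronskian filtration. Assume that $0\neq\sigma\in R_{m_0}$ has $\wt(\sigma)>0$ and that $(X,\Delta+\frac1{km_0}\dv(\sigma))$ is lc. Then $\wt(s)/m$ is unbounded above for $0\neq s\in R_m$, $m\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
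A concave function is locally Lipschitz and differentiable almost everywhere. So a lower bound for one of its directional derivatives, valid at all points of differentiability, can be integrated along every segment in that direction.

(1) On each component $X_i$, Propositions \ref{der_prop} and \ref{mono_prop} apply with $\kappa=1/k$ and $c=0$. They give $(1+\tau/k)\lambda(1)\geq\lambda(1)$, that is, $\lambda(1)\geq0$. So the restriction of $S:=\bigoplus_m\sG^{-\eta m}R_m$ to $X_i$ is full. Moreover, some $s\in R_m$ which is nonzero on $X_i$ has $\wt(s)>-\eta m$.

Take a homogeneous element which is nonzero on $X_i$ and vanishes on the other components, and multiply it by a high power of $s$. This gives an element $c_i\in S$ with the same property. Taking powers, we may assume that all $c_i$ have the same sufficiently divisible degree $m$. Then $(S_m)^j\supset\bigoplus_ic_i(S_m)^{j-1}$, and the $i$-th summand is isomorphic to the restriction of $(S_m)^{j-1}$ to $X_i$. We conclude by Theorem \ref{KK_thm} (1).

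(2) The ratios $\wt(s)/m$ are bounded below, since $V$ generates $R$. Suppose that they are bounded above. Set $B:=\Delta+\frac1{km_0}\dv(\sigma)$. For every flag,
\[
(0,-A_B(\nu))=\bigl(-1/k,-A_\Delta(\nu)\bigr)+\tfrac1{km_0}\bigl(m_0,\nu(\sigma)\bigr).
\]
The derivative of $G_\nu$ along the first summand is nonnegative by Proposition \ref{der_prop}. Multiplication by $\sigma$ shows that its derivative along the second is at least $c:=\wt(\sigma)/(km_0)>0$. Proposition \ref{mono_prop} for $(X,B)$ and $\kappa=0$ now gives $\lambda(1)\geq\lambda(1)+c\tau$, which is absurd.
\end{proof}

\section{Proofs of the theorems}\label{proof_section}

We first consider a \emph{family of pairs} over a normal variety $Z$. By this we mean a flat projective morphism $f\colon\sX\to Z$ and a $\Q$-divisor $\mathcal D$ on $\sX$ whose fibers are pairs, such that $\sH:=\sO(\epsilon k(K_{\sX/Z}+\mathcal D))$ is invertible and restricts to $\sO(H)$ on each fiber. We assume that the positive powers of $\sH$ have no higher cohomology on the fibers. Then the sheaves $\sR_m:=f_*\sH^m$ are locally free and commute with base change. We also fix an isomorphism $\sR_1\simeq V\otimes\sO_Z$.

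The relative Wronskian is regular on the smooth locus of $f$, and on the generic fiber by Lemma \ref{W_lem}. These contain all points of codimension one of the $S_2$ scheme $\sX$. So it is regular on $\sX$, and it restricts to the Wronskian of each fiber. We obtain surjections $\Phi_l\otimes\sO_Z\to\sR_l$, and thus morphisms $Z\to\Gr_l$ given by the Wronskian points.

\begin{proposition}\label{unif_prop}
Consider a family as above, and assume one of the following.
\begin{enumerate}
\item $\epsilon=1$, all geometric fibers are slc, and $0<\theta<\theta_0:=1/(2^{n+1}d)$.
\item All fibers are log Fano with $\delta_k>1$, and $\theta$ is sufficiently large.
\end{enumerate}
Then, for all sufficiently divisible $l$, the $l$-th Wronskian points of all fibers are $\theta$-stable.
\end{proposition}

\begin{proof}
We use Lemma \ref{HM_lem} and normalize the weights by $\max|w_i|=1$.

(1) The function $\theta_0\max(w_1,0)-\theta\bar w$ is continuous and positive on the compact set of normalized real weights. Choose $0<\eta<\theta_0$ with $3\eta$ smaller than its minimum.

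\begin{claim}\label{unif_claim}
For all sufficiently divisible $l$, every fiber satisfies $\dim\sG^{-\eta l}R_l\geq(1-\eta)N_l$.
\end{claim}

\begin{proof}[Proof of Claim \ref{unif_claim}]
By Noetherian induction, it suffices to treat a dense open subset of an integral closed subscheme $Z'\subset Z$. Apply Proposition \ref{key_prop} (1) to the geometric generic fiber over $Z'$ to get $m$. Let $\mathcal S$ be the $\sO_{Z'}$-subalgebra of $\sR:=\bigoplus_j\sR_j|_{Z'}$ generated by the image of the part of $\Phi_m$ of weight at least $-\eta m$. By generic freeness \cite[Lemma 8.1]{HR}, $\sR/\mathcal S$ is free after shrinking $Z'$. Then, for every $j$, the dimension of $(\sG^{-\eta m}R_m)^j\subset\sG^{-\eta jm}R_{jm}$ is the same on all fibers over $Z'$.
\end{proof}

Take $l$ large such that the claim holds for $l$ and $l/2$. Since $\sF_w$ contains $\sG$, the sum of its negative jumping numbers on $R_l$ is at least $-2\eta lN_l$.

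Let $s\in V$ be the basis element of weight $w_1$. It is nonzero on some component of $X$, and the restriction of $R_{l/2}$ to that component has dimension at least $\binom{l/2+n}{n}$. Hence $s^{l/2}\cdot\sG^{-\eta l/2}R_{l/2}$ has dimension at least
\[
\binom{l/2+n}{n}-\eta N_{l/2}\geq(2\theta_0-\eta)N_l.
\]
Its elements have weight at least $(w_1-\eta)l/2$. Therefore
\begin{align*}
\mu_l(\sF_w)&\geq-2\eta+\tfrac12(2\theta_0-\eta)\max(w_1-\eta,0)\\
&\geq\theta_0\max(w_1,0)-3\eta>\theta\bar w.
\end{align*}

(2) Replacing $Z$ by $Z\times\GL(V)$, we may assume that the weights are attached to a fixed basis $s_1,\dots,s_N$ of $V$. Set $D:=\frac1{kN}\sum\dv(s_i)$ and $D_1:=\frac1k\dv(s_1)$. Their log canonical thresholds take finitely many values on the fibers, and those of $D$ exceed $1$. So there is a rational $c\in(0,1)$ such that $(X,\Delta+(1-c)D+cD_1)$ is lc on every fiber. Let $\theta\geq4N/c$.

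If $\bar w<-1/\theta$, then $\mu_l(\sF_w)\geq-1>\theta\bar w$. Otherwise $\bar w\geq-c/(4N)$. The normalization then forces $w_1\geq1/(2N)$, so that
\[
(1-c)\bar w+cw_1\geq c/(4N).
\]
Fix an integer $g>4N/c$ and round the weights down to $w'\in\frac1g\Z^N$. Only finitely many $w'$ occur, and $(1-c)\bar w'+cw_1'>0$. The monomial $\sigma$ in the $s_i$ which defines a multiple of $(1-c)D+cD_1$ thus has positive weight for $\sF_{w'}$.

Fix $C>1+2^{n+2}(\theta+1)$. By Proposition \ref{key_prop} (2), each closed fiber has $\sF_{w'}^{Cm}R_m\neq0$ for some $m$. This condition is open on $Z$ and passes to multiples of $m$. Hence a single $m$ works for all fibers and all $w'$. Take $0\neq s\in\sF_{w'}^{Cm}R_m\subset\sF_w^{Cm}R_m$ and a large multiple $l$ of $2m$. The space $s^{l/(2m)}R_{l/2}$ has dimension $N_{l/2}\geq2^{-n-1}N_l$, and its elements have weight at least $(C-1)l/2$. Therefore
\[
\mu_l(\sF_w)\geq-1+2^{-n-2}(C-1)>\theta\geq\theta\bar w.\qedhere
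\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{fanothm}]
The assertions (1) are Proposition \ref{unif_prop} with $Z$ a point. For the assertions (2), note that by Lemma \ref{W_lem} every prime divisor $E$ over $X$ gives a function
\[
\wt_E(s):=\ord_E(s)+\epsilon kmA(E)\qquad(s\in R_m)
\]
which is superadditive under products and Wronskians.

Let $\epsilon=1$ and assume that $(X,\Delta)$ is not slc. Choose $E$ with $A(E)<0$. Then $\min(\wt_E,0)$ defines a Wronskian filtration $\sF$. Let $w$ be its weights on $V$, so that $\sF_w\subset\sF$ and $\bar w\geq kA(E)$. Take a flag whose first component is $\ord_E$. The Okounkov body of $H$ contains the origin and has nonempty interior. By Theorem \ref{KK_thm}, a fixed positive proportion of the jumping numbers of $\sF$ on $R_l$ are at most $klA(E)/2$ for large $l$. Hence $\mu_l(\sF_w)\leq\mu_l(\sF)\leq-\gamma$ for some $\gamma>0$ and all large $l$. The point is therefore $\theta$-unstable once $0<\theta<\gamma/(k|A(E)|)$.

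Let $(X,\Delta)$ be log Fano with $\delta_k<1$. There are a basis $s_i$ and a divisor $E$ with $\frac1N\sum\ord_E(s_i)>kA(E)$. So the weights $w$ of $\wt_E$ on $V$ satisfy $\bar w>0$. There is a constant $C$ with $\ord_E\leq Cl$ on $R_l\setminus\{0\}$ for all $l$. Thus $\mu_l(\sF_w)\leq C<\theta\bar w$ for $\theta>C/\bar w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modthm}]
The space $M$ is the coarse moduli space of a proper Deligne--Mumford stack; see \cite[Chapter 8]{K23} for stable pairs and \cite{X} for K-stable pairs. By boundedness we can choose $k$ such that, for every member, $H$ is Cartier, $V$ generates $R$, and the positive multiples of $H$ have no higher cohomology. In the log Fano case we also require $\delta_k>1$ for every member. This is possible because $\delta$ is lower semicontinuous and $\delta_k\to\delta$ uniformly in bounded families \cite{BL}.

Let $M^\nu$ be the normalization of $M$, and let $Z$ be the space of frames of $\sR_1$ over the normalized stack. The Wronskian points give an equivariant morphism $\psi\colon Z\to P$ with dense image. Apply Proposition \ref{unif_prop} to finitely many \'etale charts of $Z$. It gives $\theta$ and arbitrarily large $l$ such that $\psi(Z)$ lies in the stable locus $P^s$. So $\psi$ induces a morphism
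\[
M^\nu\longrightarrow P^s/\GL(V)\subset P\git_\theta\GL(V)
\]
with dense image. It is surjective onto $P\git_\theta\GL(V)$, since $M^\nu$ is proper. The fiber of the quotient map through a stable point is a single orbit. Hence the semistable locus of $P$ equals $\psi(Z)$, which proves (1).

We now show that $[X,\Delta]_l$ determines $(X,\Delta)$ for large $l$. The summand $V^{\otimes l}$ of $\Phi_l$ gives the Hilbert point. This determines $X\subset\pr^{N-1}$, the ring $R$, and then the map $\Phi_l\to R_l$. Since $X$ is reduced, the summands $\Phi_j\otimes V^{\otimes(l-j)}$ determine the maps $\Phi_j\to R_j$ for $j\leq l$. So the point determines $W_r$ on $R_m$, for a fixed admissible $(m,r)$ with $m*r\leq l$.

As $r<m$, the space $R_m$ generates $r$-jets at every smooth point of $X$. So the common zero scheme of these Wronskians on the smooth locus is exactly $q\Delta$. This determines $\Delta$.

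Thus $M^\nu\to M$ and $M^\nu\to P\git_\theta\GL(V)$ have the same fibers on closed points. The image of $M^\nu$ in the product of the two targets maps finitely and bijectively to each of them. In characteristic zero such a morphism induces an isomorphism of seminormalizations. This proves (2).
\end{proof}

\begin{thebibliography}{MFK}

\bibitem[AZ]{AZ} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem[B]{B} R.~Berman, \emph{K\"ahler-Einstein metrics, canonical random point processes and birational geometry}, arXiv:1307.3634.

\bibitem[Bir]{Bir} C.~Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[BJ]{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BL]{BL} H.~Blum and Y.~Liu, \emph{Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

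\bibitem[BC]{BC} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011).

\bibitem[FR]{FR} J.~Fine and J.~Ross, \emph{A note on positivity of the CM line bundle}, Int. Math. Res. Not. (2006).

\bibitem[Fn]{Fn} O.~Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. \textbf{187} (2018).

\bibitem[F]{F} K.~Fujita, \emph{On Berman-Gibbs stability and K-stability of $\Q$-Fano varieties}, Compos. Math. \textbf{152} (2016).

\bibitem[FO]{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[G]{G} D.~Gieseker, \emph{Lectures on moduli of curves}, Tata Institute, 1982.

\bibitem[HR]{HR} M.~Hochster and J.~Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen-Macaulay}, Adv. Math. \textbf{13} (1974).

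\bibitem[KK]{KK} K.~Kaveh and A.~Khovanskii, \emph{Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[Ke]{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[K+]{K+} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[K13]{K13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[K23]{K23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KP]{KP} S.~Kov\'acs and Zs.~Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

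\bibitem[LXZ]{LXZ} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[M]{M} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977).

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[O1]{O1} Y.~Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).

\bibitem[O2]{O2} Y.~Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. \textbf{177} (2013).

\bibitem[R]{R} D.~Rees, \emph{Izumi's theorem}, in Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, \emph{Filtrations and test-configurations}, with an appendix by S.~Boucksom, Math. Ann. \textbf{362} (2015).

\bibitem[V]{V} E.~Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

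\bibitem[WX]{WX} X.~Wang and C.~Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. \textbf{163} (2014).

\bibitem[X]{X} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.

\end{thebibliography}

\end{document}
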